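\documentclass[12pt]{amsart}
\usepackage{hyperref,fullpage,amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\err}{err}

\begin{document}
\title{Prime pairs in Beatty sequences up to small cofactors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
It is conjectured that for every irrational $\alpha>0$ and real $\beta$, the number $\lfloor\alpha p+\beta\rfloor$ is prime for infinitely many primes $p$. We prove this up to a cofactor of size at most $(\log p)^C$, with $C$ absolute. The method breaks the parity barrier for this problem. For each $k\ge500$, the number $\lfloor\alpha p+\beta\rfloor$ is infinitely often a product of exactly $k$ primes. If $\alpha$ is of finite type, the M\"obius function has mean zero along $\lfloor\alpha p+\beta\rfloor$, and the largest prime factor obeys Dickman's law.
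\end{abstract}
\maketitle

\section{Introduction and statement of results}

The Twin Prime Conjecture asks for infinitely many points with prime coordinates on the line $y=x+2$. A line of irrational slope contains at most one lattice point, but one can ask for prime points just below it. This leads to the \emph{Beatty sequences} $\{\lfloor\alpha n+\beta\rfloor\}_{n\ge1}$ and to the following problem, stated by Li and Pan \cite{LP}.

\begin{conjecture}
If $\alpha>0$ is irrational and $\beta$ is real, then $\lfloor\alpha p+\beta\rfloor$ is prime for infinitely many primes $p$.
\end{conjecture}

Without the requirement that the index be prime, the primes in a Beatty sequence are well understood. Banks and Shparlinski \cite{BS} counted them in arithmetic progressions. Chua, Park, and Smith \cite{CPS} used Maynard's sieve to find bounded gaps between them when $\alpha$ is of finite type, and Baker and Zhao \cite{BZ} removed the condition on the type.

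Much less is known about the conjecture itself. It holds for almost all $\alpha$ \cite{LP}. For an arbitrary irrational $\alpha$, Vaughan \cite{Vau} showed that $\lfloor\alpha p+\beta\rfloor$ infinitely often has at most four prime factors, and Harman \cite{Har} reduced this to three. Matom\"aki and Zuniga-Alterman \cite{MZ} have refined Harman's theorem. These results guarantee a prime factor of size about $p^{1/3}$. As they come from weighted sieves, they cannot tell whether the number of prime factors is even or odd.

For the rational line $y=x-1$, the parity barrier was recently overcome by OpenAI \cite{OA1,OA2}, building on work of Helfgott and Radziwi\l\l\ \cite{HR} and Pilatte \cite{Pil}. Estimates for the M\"obius function at shifted primes have followed (see \cite{Lic}). On irrational lines, Ter\"av\"ainen and Walker \cite{TW} treated logarithmically averaged correlations of two bounded multiplicative functions. We break the parity barrier on every irrational line with one of the two variables prime.

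Throughout, $\alpha>0$ is irrational, $\beta$ is real, and $0<c\le1$. We write $\{x\}$ for the fractional part of $x$ and $\langle x\rangle$ for its distance to the nearest integer. Recall that $\alpha$ is of \emph{finite type} if $\langle q\alpha\rangle\gg q^{-A}$ for some $A$ and all $q\geq1$, as is the case for algebraic $\alpha$ and for $\pi$. For such $\alpha$ let $\mathcal X_\alpha=[2,\infty)$. Otherwise let $\mathcal X_\alpha$ consist of the numbers $q^{20}$, where $q$ runs over the denominators of the convergents to $\alpha$.

\begin{theorem}\label{main}
For every integer $k\ge500$ there is a constant $C_k$, depending only on $k$, with the following property. For all large $x\in\mathcal X_\alpha$ there are $\gg x/(\log x)^2$ primes $p\le x$ such that $\{\alpha p+\beta\}<c$ and
$$\lfloor\alpha p+\beta\rfloor=sp',\qquad p'\text{ prime},\qquad s\le(\log x)^{C_k},$$
where $s$ is a product of exactly $k-1$ distinct primes.
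\end{theorem}

Since $\mathcal X_\alpha$ is always unbounded, no Diophantine condition is needed for the next statement.

\begin{corollary}
There is an absolute constant $C$ such that, for every irrational $\alpha>0$ and real $\beta$, the number $\lfloor\alpha p+\beta\rfloor$ has a prime factor exceeding $p/(\log p)^C$ for infinitely many primes $p$. For each $k\ge500$, it is a product of exactly $k$ distinct primes for infinitely many primes $p$.
\end{corollary}

We also describe $\lfloor\alpha p+\beta\rfloor$ for a typical prime $p$. Let $P^+(n)$ and $P^-(n)$ be the largest and smallest prime factors of $n$, and let $\rho$ be Dickman's function. The finitely many $p$ with $\alpha p+\beta<2$ are ignored.

\begin{theorem}\label{typical}
Fix $u\ge1$. As $x\to\infty$ in $\mathcal X_\alpha$, we have
$$\sum_{p\le x}\mu(\lfloor\alpha p+\beta\rfloor)=o(\pi(x))\quad\text{and}\quad\#\{p\le x:P^+(\lfloor\alpha p+\beta\rfloor)\le x^{1/u}\}\sim\rho(u)\pi(x).$$
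\end{theorem}

\begin{remark}
We have not optimized the number $500$. The method needs a cofactor as large as a power of $\log p$, so it does not prove the conjecture.
\end{remark}

\begin{remark}
The one recent theorem that we use is the zero-free half-plane for $\zeta(s)$ from \cite{OA3}. It enters only in Lemma \ref{disp}.
\end{remark}

Section \ref{prelim} outlines the method and collects the results we quote. Section \ref{reduce} reduces Theorems \ref{main} and \ref{typical} to a mean square estimate, Proposition \ref{meansq}, which is proved in Section \ref{graph}.

\section{Preliminaries}\label{prelim}

\subsection{Overview of the method}
We count solutions of $\lfloor\alpha n+\beta\rfloor=sh$, where $n$ carries a bilinear weight, $h$ carries an arbitrary weight, and $s$ is a product of small primes. Three opening moves are taken from \cite[Section 3]{OA1}. We apply Cauchy's inequality in $h$, regroup the four large variables into two lattice vectors, and multiply both copies of $s$ by a common product of many small primes. This gives a sum of bilinear forms on small graphs of large degree.

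In \cite{OA1} the edges are defined by an exact determinant equation, and a long analysis of walks follows. Our edges are defined by an inequality involving $\alpha$, and we argue differently. The graphs fall into long families with a common vertex set, along which the edges are governed by an irrational rotation of a three-dimensional torus. Each vertex is labelled by one prime factor $v$ of $s$, and the Chinese Remainder Theorem attaches an independent random variable to each label. A matrix concentration inequality then shows that a typical graph in the family behaves like a random graph.

\subsection{Notation and quoted results}
Fix $0<\eta\le1/10$ and put $\gamma=\eta/100$. We call $X$ \emph{regular} if there are coprime integers $a,q$ with
$$|\alpha-a/q|\le q^{-2},\qquad X^\eta\le q\le X^{1/10}.$$
For a suitable $\eta=\eta(\alpha)$, every $X\in[x^{1/2},x]$ is regular when $x\in\mathcal X_\alpha$ is large. For finite type this follows from Dirichlet's theorem, and otherwise we take $\eta=1/20$. From now on $X$ is large and regular, and
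$$L=\log X,\qquad Z=\exp(L^{1/4}),\qquad e(x)=e^{2\pi ix}.$$
An integer is \emph{rough} if it has no prime factor $\le Z$, and $\tau$ is the divisor function. Implied constants may depend on $\alpha,\beta,c,\eta$, on an arbitrarily small $\epsilon>0$, and on the integer $K$ introduced in Section \ref{reduce}.

\begin{theorem}[\cite{OA3}]
The function $\zeta(s)$ has no zeros with $\operatorname{Re}s>11/12$.
\end{theorem}

It follows that $\zeta'/\zeta(s)\ll\log(|s|+2)$ on $\operatorname{Re}s=23/24$. Moving the contour in Perron's formula to this line and summing by parts, we obtain
\begin{equation}\label{qrh}
\sum_{V<p\le2V}p^{it}\ll\frac V{1+|t|}+V^{23/24}L^2\qquad(2\le V\le X,\ |t|\le X^3).
\end{equation}

We also need the matrix form of Bernstein's inequality. Norms of matrices are operator norms.

\begin{theorem}[\cite{Tro}, Theorem 1.4]\label{bern}
Let $M_j$ be finitely many independent symmetric $n\times n$ random matrices with mean zero and $\|M_j\|\le b$. For $t>0$,
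$$\mathbb P\Bigl(\Bigl\|\sum_jM_j\Bigr\|\ge t\Bigr)\le2n\exp\Bigl(\frac{-t^2/2}{\|\sum_j\E M_j^2\|+bt/3}\Bigr).$$
\end{theorem}

\subsection{Uniform distribution modulo 1}
The discrepancy of a sequence in $(\R/\Z)^r$ is taken with respect to boxes. It is bounded by the Erd\H os--Tur\'an--Koksma inequality.

\begin{theorem}[\cite{KN}, Chapter 2, Section 2]\label{ETK}
For $H\ge1$, the discrepancy of $\mathbf x_1,\dots,\mathbf x_R\in(\R/\Z)^r$ is
$$\ll_r\frac1H+\sum_{0<|\mathbf h|_\infty\le H}\ \prod_{i=1}^r\frac1{1+|h_i|}\,\Bigl|\frac1R\sum_{j\le R}e(\mathbf h\cdot\mathbf x_j)\Bigr|.$$
\end{theorem}

\begin{definition}
Let $|x_m|,|y_l|\le1$. A function $F$ is of \emph{Type I} if
$$F(n)=\one_{X<n\le2X}\sum_{m\mid n,\ m\le X^{1/5}}x_m.$$
It is of \emph{Type II} if $F(n)=\sum_{ml=n}x_my_l$, where the coefficients are supported on rough $m\in(M,2M]$ and rough $l\in(N,2N]$, with
$$X^{1/10}\le M\le X^{1/2}/Z,\qquad X/4\le MN\le2X.$$
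\end{definition}

Let $\mathcal P$ be the set of primes in $(X,2X]$. Let $\mathcal E$ be the set of integers in $(X,2X]$ that are products of two primes exceeding $X^{1/2}/Z$. By the Brun--Titchmarsh inequality and Mertens' theorem,
\begin{equation}\label{E2}
\#(\mathcal E\cap I)\ll|I|L^{-7/4}\quad\text{for every interval $I$ with }|I|\ge X^{3/4}.
\end{equation}
Let $\chi_r(n)$ be the indicator of $\{(\alpha n+\beta)/r\}<c/r$. This condition says that $r\mid\lfloor\alpha n+\beta\rfloor$ and $\{\alpha n+\beta\}<c$.

\begin{lemma}\label{vino}
Let $F$ be of Type I or II, or the indicator of $\mathcal P$ or $\mathcal E$. For every interval $I$ and every $r\le X^\gamma$,
$$\sum_{n\in I}F(n)\bigl(\chi_r(n)-c/r\bigr)\ll X^{1-3\gamma}.$$
\end{lemma}

\begin{proof}
Let $1\le j\le X^{4\gamma}$. Choose a reduced fraction $a'/q'$ with $q'\le4qr$ and $|j\alpha/r-a'/q'|\le1/(4qrq')$. Then $\langle jq'\alpha\rangle\le1/(4q)$, which forces $jq'>q/2$. Thus
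\begin{equation}\label{minor}
|j\alpha/r-a'/q'|\le q'^{-2},\qquad X^{\eta/2}\le q'\le X^{1/5}.
\end{equation}
Vinogradov's estimates for linear sums, bilinear sums and sums over primes \cite[Chapter 13]{IK} give $\sum_{n\in I}F(n)e(j\alpha n/r)\ll X^{1-\eta/5}$. The same holds for $F=\one_{[1,8X]}$. Now approximate $\chi_r$ by Vaaler's polynomial of degree $\lfloor X^{4\gamma}\rfloor$ in $(\alpha n+\beta)/r$. The error is majorized by a normalized Fej\'er kernel, and since $F\ll X^\epsilon$ it contributes $O(X^{1-4\gamma+\epsilon})$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{typical}}\label{reduce}

Fix an integer $K\ge498$. Let $P_1,\dots,P_K,V$ be distinct powers of $2$ in $[L^K,\exp(L^{1/1000})]$, and suppose that
$$V\ge Y^{10},\qquad\text{where }Y=P_1\cdots P_K.$$
Let $\mathcal P_i$ and $\mathcal V$ be the sets of primes in $(P_i,2P_i]$ and $(V,2V]$. Put
$$\mathcal A=\{p_1\cdots p_K:p_i\in\mathcal P_i\},\qquad\mathcal S=\{av:a\in\mathcal A,\ v\in\mathcal V\},\qquad S=YV,\qquad\sigma=\sum_{s\in\mathcal S}\frac1s.$$
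Then $S<s\ll S$ for $s\in\mathcal S$, and $S=Z^{o(1)}$. For an integer $b$, let $\nu(b)$ be the number of $p\in\mathcal P$ with $b\le\alpha p+\beta<b+c$. Both theorems rest on the next result.

\begin{theorem}\label{key}
For every function $\delta$ with $|\delta|\le1$,
$$\sum_{s\in\mathcal S}\sum_h\delta(h)\nu(sh)=\frac c{\alpha L}\sum_{s\in\mathcal S}\ \sum_{\alpha X<sh\le2\alpha X}\delta(h)+O\bigl(\sigma XL^{-7/4}+XL^{4-K/80}\bigr).$$
If $\delta$ is supported on the primes, then $L^{-7/4}$ may be replaced by $L^{-11/4}$.
\end{theorem}

Note that $4-K/80<-2.2$.

\begin{proof}[Deduction of Theorem \ref{main} from Theorem \ref{key}]
Take $X=x/2$ and $K=k-2$, and let $\delta$ be the indicator of the primes. Choose powers of $2$ with
$$L^{(2i-1)K}\le P_i\le L^{2iK},\qquad L^{20K^3}\le V\le L^{40K^3}.$$
Then $\sigma\asymp(\log L)^{-K-1}$, so the sum in Theorem \ref{key} is $(c+o(1))\sigma X/L^2$. There are $\gg(\log L)^{K+1}$ choices of the parameters, and they give disjoint sets $\mathcal S$ of integers below $L^{43K^3}$. A prime $p$ determines $sh$, and hence $s$, so it is counted at most once. Summing over the choices proves the theorem.
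\end{proof}

\begin{proof}[Deduction of Theorem \ref{typical} from Theorem \ref{key}]
Take $c=1$ and $K=498$. It suffices to treat the primes in $(X,2X]$ for $x/\log x\le X\le x/2$. For $1\le i\le499$, let $\mathcal Q_i$ be the set of primes in $(2^{a_i},2^{b_i}]$, where $a_i=\lceil L^{(2i-1)/10^6}\rceil$ and $b_i=\lfloor L^{2i/10^6}\rfloor$. Then $\lambda_i=\sum_{p\in\mathcal Q_i}1/p\to\infty$. Put
$$\varpi(b)=\prod_{i\le499}\lambda_i^{-1}\#\{p\in\mathcal Q_i:p\mid b\}.$$
Expanding the square and using Lemma \ref{vino}, we find
$$\sum_b\nu(b)(\varpi(b)-1)^2\ll\frac XL\sum_i\frac1{\lambda_i}=o(X/L).$$
Similarly $\sum_{b\le2\alpha X}(\varpi(b)-1)^2=o(X)$.

Suppose that $|f|\le1$ and that, for a fixed sign, $f(pn)=\pm f(n)$ for all $n$ and all $p\in\bigcup\mathcal Q_i$. Split $\prod\mathcal Q_i$ into dyadic boxes, of which there are at most $\prod b_i\le L^{1/4}$. Apply Theorem \ref{key} to each box, with $\delta=f$ and $\mathcal V\subset\mathcal Q_{499}$, and divide the sum by $\prod\lambda_i$. This gives
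$$\sum_b\nu(b)f(b)\varpi(b)=\frac1{\alpha L}\sum_{\alpha X<b\le2\alpha X}f(b)\varpi(b)+o(X/L).$$
By Cauchy's inequality we may delete $\varpi$ from both sides.

For the second assertion, take $f$ to be the indicator of $P^+(b)\le x^{1/u}$ and use Dickman's theorem. For the first, take $f(b)=(-1)^j\mu(b')$, where $b$ has $j$ prime factors in $\bigcup\mathcal Q_i$, counted with multiplicity, and $b'$ is what remains when they are removed. Then $f(b)=\mu(b)$ unless $p^2\mid b$ for some $p\in\bigcup\mathcal Q_i$. Such $b$ contribute $o(X/L)$ to the left side by Lemma \ref{vino}, and trivially to the right side. The Prime Number Theorem finishes the proof.
\end{proof}

We turn to Theorem \ref{key}. For a function $F$ and real $y$, define
$$\Phi(y)=\sum_{y\le\alpha n+\beta<y+c}F(n),\qquad G(y)=G_F(y)=\sum_{s\in\mathcal S}\Phi(sy).$$
The sum in Theorem \ref{key} is $\sum_h\delta(h)G_F(h)$ with $F=\one_{\mathcal P}$. The main point is that $G$ has the same mean square on the integers as on the real line.

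\begin{proposition}\label{meansq}
If $F$ is of Type I or II, then
$$\sum_{h\in\Z}|G(h)|^2-\int_\R|G(y)|^2\,dy\ll XSL^{2-K/40}.$$
\end{proposition}

We assume this for the rest of the section. Partition $\R$ into intervals $I=[h_0,h_1)$ with integer endpoints and length $\lfloor X/(SL^K)\rfloor$. Let $G^\flat$ equal $|I|^{-1}\int_IG$ on each $I$, and define a seminorm by $\|F\|_*=\sum_h|G_F(h)-G_F^\flat(h)|$. Trivially $\|F\|_*\ll S\sum_n|F(n)|$.

\begin{lemma}\label{disp}
If $F$ is of Type I or II, then $\|F\|_*\ll XL^{1-K/80}$.
\end{lemma}

\begin{proof}
The function $G$ is supported on $y\asymp X/S$. Put $g(x)=G(e^x)$ and $\phi(x)=\Phi(e^x)$. By Cauchy's inequality and Plancherel's theorem,
\begin{align*}
\int|G-G^\flat|^2&\ll\frac XS\sup_{|\theta|\ll L^{-K}}\int|g(x+\theta)-g(x)|^2\,dx\\
&\ll\frac XS\int|\widehat\phi(t)|^2\Bigl|\sum_{s\in\mathcal S}s^{it}\Bigr|^2\min(1,|t|L^{-K})^2\,dt.
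\end{align*}
For $|t|\le X^3$, applying (\ref{qrh}) to the variable $v$ gives $|\sum s^{it}|\min(1,|t|L^{-K})\ll SL^{-K}$. Also $\int|\phi|^2\ll X^{-1}\sum_{n\le8X}\tau(n)^2\ll L^3$. The range $|t|>X^3$ is negligible, because $\phi$ has total variation $O(XL)$ and so $\widehat\phi(t)\ll XL/|t|$. Hence $\int|G-G^\flat|^2\ll XSL^{3-2K}$.

For each of the $O(L^K)$ relevant intervals $I$, Lemma \ref{vino} gives
$$\sum_{h\in I}G(h)-\int_IG=\sum_{s\in\mathcal S}\Bigl(\sum_{\alpha n+\beta\in sI}F(n)\bigl(\chi_s(n)-c/s\bigr)+O(X^\epsilon)\Bigr)\ll X^{1-2\gamma}.$$
As $G^\flat\ll X^\epsilon$, the sum of $G\overline{G^\flat}$ over $\Z$ differs from its integral by $O(X^{1-\gamma})$. The sum and the integral of $|G^\flat|^2$ are equal. With Proposition \ref{meansq} we conclude that $\sum_h|G(h)-G^\flat(h)|^2\ll XSL^{2-K/40}$, and Cauchy's inequality gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
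Let $F_0=\one_{\mathcal P}+\one_{\mathcal E}$. This is the indicator of those $n\in(X,2X]$ with no prime factor $\le z_1=X^{1/2}/Z$. Put $z=X^{1/10}$. Let $\mathcal M$ be the set of squarefree $m$ with all prime factors in $(Z,z_1]$ and $m/P^-(m)\le z<m$. Such an $m$ is prime or at most $z^2$, so $\mathcal M\subset(z,z_1]$. For $X<n\le2X$ we have
\begin{equation}\label{decomp}
F_0(n)=\one_{n\text{ rough}}\sum_{\substack{m\mid n,\ m\le z\\m\text{ rough}}}\mu(m)+\sum_{\substack{ml=n,\ m\in\mathcal M\\P^-(l)\ge P^-(m)}}\mu(m).
\end{equation}
This is clear unless $p=P^-(n)$ lies in $(Z,z_1]$. In that case pair $m$ with $mp$ in the first sum, where $p\nmid m$. The unpaired terms cancel the second sum.

In the first term of (\ref{decomp}), replace $\one_{n\text{ rough}}$ by the upper bound sieve of level $z$ from the Fundamental Lemma \cite[Lemma 6.3]{IK}. The result is of Type I. Comparison with the lower bound sieve shows that the error has $\ell^1$ norm $O(X\exp(-L^{1/2}))$, so its seminorm is negligible.

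In the second term, split $m$ and $l$ into $O(L)$ dyadic boxes. For integers $0\le i,j\le8X$ we can write $\one_{i\ge j}=\int_0^1\psi(\theta)e(\theta i-\theta j)\,d\theta$ with $\int|\psi|\ll L$. This separates the variables in the conditions $P^-(l)\ge P^-(m)$ and $\lfloor X/m\rfloor<l\le\lfloor2X/m\rfloor$. So the second term is a combination of Type II functions with total weight $O(L^3)$, and Lemma \ref{disp} gives
\begin{equation}\label{F0}
\|F_0\|_*\ll XL^{4-K/80}.
\end{equation}

Next we evaluate $G^\flat_{F_0}$. By (\ref{E2}) and the Prime Number Theorem, a given $s$ contributes $c/(\alpha L)+O(L^{-7/4})$ on the intervals $I\subset(\alpha X/s,2\alpha X/s]$. It contributes $O(1)$ on $O(1)$ further intervals, and zero elsewhere. Therefore
$$\sum_h\delta(h)G^\flat_{F_0}(h)=\sum_{s\in\mathcal S}\ \sum_{\alpha X<sh\le2\alpha X}\delta(h)\Bigl(\frac c{\alpha L}+O(L^{-7/4})\Bigr)+O(XL^{-K}).$$

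In view of (\ref{F0}), it remains to bound the contribution of $\mathcal E$ to $\sum_h\delta(h)G_{F_0}(h)$. This is at most $\sum_s\sum_{n\in\mathcal E}\chi_s(n)\ll\sigma XL^{-7/4}$, by (\ref{E2}) and Lemma \ref{vino}. If $\delta$ is supported on primes, we apply an upper bound sieve to the integers $\lfloor\alpha n+\beta\rfloor/s$ with $n\in\mathcal E$ and $\chi_s(n)=1$. For $r\le X^{\gamma/2}$, the number of them divisible by $r$ is $c\,\#\mathcal E/(sr)+O(X^{1-3\gamma})$. The sieve therefore saves a further factor $L$.
\end{proof}

\section{Proof of Proposition \ref{meansq}}\label{graph}

For an interval $I$, put $\err(I)=\#(I\cap\Z)-|I|$. Let $I_s(n)$ be the set of $y$ with $sy\le\alpha n+\beta<sy+c$. The quantity to be estimated is
\begin{equation}\label{Sigma}
\Sigma=\sum_{s,s'\in\mathcal S}\sum_{n,n'}F(n)\overline{F(n')}\err(I),\qquad I=I_s(n)\cap I_{s'}(n').
\end{equation}
Here $|I|<1/S$, and $I$ is empty unless $t=ns'-n's$ satisfies $|t|\ll S$.

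Suppose first that $F$ is of Type I. Fix $s,s',t$ and the divisors $m\mid n$ and $m'\mid n'$. Then $n$ runs over a progression with difference $r=[ms',m's]/s'\le X^{1/2}$, and $I$ is the translate by $\alpha n/s$ of a fixed interval. By Theorem \ref{ETK}, the sum over $n$ is
$$\ll X^{1-\gamma}/r+\sum_{j\le X^\gamma}\min\bigl(X/r,\langle j\alpha r/s\rangle^{-1}\bigr).$$
Each $r$ arises from $O(X^\epsilon)$ pairs $m,m'$. By (\ref{minor}) with modulus $s$, the sum of the minimum over $r\le X^{1/2}$ is $\ll L(X/q'+X^{1/2}+q')\ll X^{1-\eta/3}$. Hence $\Sigma\ll X^{1-\gamma+\epsilon}$, which suffices. From now on $F$ is of Type II.

\subsection{Cells}
Write $n=m'l$ and $n'=ml'$, and put $f(m,l)=\overline{x_m}y_l$. The coefficient in (\ref{Sigma}) becomes $f(m,l)\overline{f(m',l')}$. Both $(m,l)$ and $(m',l')$ are rough and divide $t$. If either exceeds $1$, then $t=0$, and so $s=s'$ and $n=n'$. These terms contribute
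$$\ll\sum_{n\asymp X}\tau(n)^2\tau(\lfloor\alpha n+\beta\rfloor)\ll XL^9,$$
which is acceptable because $S\ge L^{K^2}$. We discard them.

Put
$$J=\lceil L^{1/10}\rceil,\qquad d=J^K,\qquad U=dY,\qquad\Pi=\prod_{i\le K}\binom{\#\mathcal P_i}J.$$
Then $d\le Y$ and $U\le Y^2$. Consider the squarefree integers composed of exactly $J-1$ primes from each $\mathcal P_i$. There are at least $d\Pi/Y$ of them, and they lie in at most $KJ$ dyadic ranges. So we can choose a set $\mathcal D\subset(D^*,2D^*]$ of such integers, with $D^*\ge Y^{J-1}$ and
\begin{equation}\label{pads}
d\Pi\ll LY\,\#\mathcal D.
\end{equation}
Set $W=D^*S$, $B=\lceil M^2W\rceil$ and $R=\lceil2N/(MW)\rceil$. Since $N/M\ge Z^2/4$, we have
$$\Pi V\le W,\qquad\log W\ll L^{0.101},\qquad R\ge Z,\qquad BR\ll X.$$

A \emph{vertex} is a tuple $u=(m,l,D,v)$, where $m\in(M,2M]$ is rough, $D\in\mathcal D\cdot\mathcal A$, $v\in\mathcal V$, and $l\in\Z$ is coprime to $mDv$. We call $D_u=D$ its \emph{pad}, $v_u=v$ its \emph{label}, and $\vartheta(u)=l/(mDv)$ its \emph{position}. We write $f(u)=f(m,l)$. The pair $(mDv,l)$ determines $u$.

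Insert an average over $D_0\in\mathcal D$ in (\ref{Sigma}). To the term with $s=av$ and $s'=a'v'$ attach the vertices
$$u=(m,l,D_0a,v),\qquad w=(m',l',D_0a',v').$$
If the term is nonzero, then $0<\vartheta(u)<R$ and
$$|\vartheta(u)-\vartheta(w)|=\frac{|t|}{mm'D_0ss'}\ll\frac1B.$$
For $0\le i<BR$, define \emph{cell} $i$ as follows. Its \emph{rows} are the vertices $u$ with $i\le B\vartheta(u)<i+1$. Its \emph{columns} are the vertices $w$ with $|B\vartheta(w)-i|\le C_0$, for a large constant $C_0$. Every nonzero term belongs to exactly one cell. Distinct fractions $l/m$ differ by at least $1/(4M^2)$, so
\begin{equation}\label{sparse}
\text{a cell has $O(1)$ vertices with a given pad and label.}
\end{equation}

The substitution $l\mapsto l+\kappa mDv$ adds $\kappa$ to every position. It therefore identifies the vertices of cell $i$ with those of cell $i+\kappa B$. It adds $\kappa mm'D_0$ to both $n/s$ and $n'/s'$, and so
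\begin{equation}\label{shift}
I\ \text{ is replaced by }\ I+\kappa\alpha mm'D_0.
\end{equation}
We will fix $0\le i<B$ and average over $0\le\kappa<R$.

\begin{lemma}\label{good}
For all but $O(B/W)$ of the cells $0\le i<B$, there are integers $q_1,q_2$ with the following properties.
\begin{enumerate}
\item To each vertex $u=(m,l,D,v)$ of the cell is attached a primitive integral binary linear form $\ell_u$, with coefficients $O(W^2)$, such that $\ell_u(q_1,q_2)=mDv$. Distinct vertices have non-proportional forms.
\item Put $\xi_\kappa=\kappa\alpha(q_1^2,q_1q_2,q_2^2)$. For every positive integer $\Omega\le Z^{1/100}$, the points $\xi_\kappa/\Omega$ with $0\le\kappa<R$ have discrepancy $O(Z^{-1/100})$ in $(\R/\Z)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a reduced fraction $b_1/q_1$ with $q_1\le M$ and $|i/B-b_1/q_1|\le1/(q_1M)$. Choose $b_2$ and $1\le q_2\le q_1$ with $b_1q_2-b_2q_1=1$. We discard the $O(B/W)$ cells with $q_1\le M/W$.

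Write $(mDv,l)=g_1(q_1,b_1)+g_2(q_2,b_2)$, and let $\ell_u$ have coefficients $g_1,g_2$. Since $mDv\ll MW$ and $\vartheta(u)-i/B\ll1/B$, we have $|g_2|=|mDvb_1-lq_1|\ll W$. Hence $g_1\ll W^2$. The vectors $(mDv,l)$ are distinct and primitive, with positive first coordinate. This proves (1).

Let $\varphi\ne0$ be an integral binary quadratic form with coefficients of size at most $Z^{1/100}$. It is nonzero at one of $(1,0),(0,1),(1,1)$. Apply Weyl's inequality along lines in that direction, recalling that $X^\eta\le q\le M$. We get
$$\sum_{q_1,q_2\le M}e(j\alpha\varphi(q_1,q_2))\ll M^2X^{-\eta/3}\qquad(1\le j\le Z).$$
By Theorem \ref{ETK}, only $O(M^2Z^{-1/2})$ pairs have $\langle\alpha\varphi(q_1,q_2)\rangle<Z^{-1/2}$. There are $O(Z^{3/100})$ forms, and each pair comes from $O(W^2)$ of the remaining cells. We discard these cells too, again $O(B/W)$ in number.

For the other cells, $\langle\alpha\varphi(q_1,q_2)/\Omega\rangle\ge Z^{-0.51}$ for every such $\varphi$. Since $R\ge Z$, part (2) follows from Theorem \ref{ETK} on summing geometric series.
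\end{proof}

Call these cells \emph{good}, and fix one. For a term of the cell, with vertices $u,w$ and interval $I$, let $\mathbf c_{uw}\in\Z^3$ be the coefficient vector of the quadratic form $\ell_u\ell_w$. Put $\Omega_{uw}=D_0ss'$ and $p_{uw}=|I|$, and for $\xi\in\R^3$ define
$$z_{uw}(\xi)=\frac{\mathbf c_{uw}\cdot\xi}{\Omega_{uw}},\qquad A_{uw}(\xi)=\#\bigl((I+z_{uw}(\xi))\cap\Z\bigr)\in\{0,1\}.$$
Lemma \ref{good}(1) gives $z_{uw}(\xi_\kappa)=\kappa\alpha mm'D_0$. By (\ref{shift}), the corresponding value of $\err$ in cell $i+\kappa B$ is $A_{uw}(\xi_\kappa)-p_{uw}$.

For a periodic function $\psi$ on $\R^3$, let $\E\psi$ be its mean over a period, and let $\Av\psi=R^{-1}\sum_{0\le\kappa<R}\psi(\xi_\kappa)$. Thus $\E A_{uw}=p_{uw}$. We say that $\psi$ has \emph{complexity} at most $Q$ if $|\psi|\le Q$, if $\psi$ has an integer period $\Omega\le Q$ in each variable, and if $\psi$ is locally constant on $[0,\Omega]^3$ away from at most $Q$ planes. Then
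\begin{equation}\label{transfer}
\Av\psi=\E\psi+O(Z^{-1/1000})\quad\text{whenever }Q\le Z^{1/2000}.
\end{equation}
Indeed, cut $[0,\Omega)^3$ into $H^3$ equal cubes, where $H=\lceil Z^{1/500}\rceil$. The function is constant on all but $O(QH^2)$ of them. By Lemma \ref{good}(2), the error is $O(Q^2/H+QH^3Z^{-1/100})$.

Call $\psi$ \emph{tame} if it has complexity $W^{O(1)}$. Each $A_{uw}$ is tame, and so is a sum of $W^{O(1)}$ tame functions with a common period of size $W^{O(1)}$. A product of $O(\log W)$ tame functions has complexity $\exp(O(\log^2W))=Z^{o(1)}$, so (\ref{transfer}) applies to it.

\subsection{A random matrix estimate}
Fix a partition $\mathcal V=\mathcal V_1\cup\mathcal V_2$. Keep only the rows with label in $\mathcal V_1$ and the columns with label in $\mathcal V_2$, and only those whose pad is squarefree. Write $u\sim w$, and call the pads adjacent, if $D_u=D_0a$ and $D_w=D_0a'$ with $D_0\in\mathcal D$ and coprime $a,a'\in\mathcal A$. Then $D_0=(D_u,D_w)$ is determined. We set $A_{uw}=p_{uw}=0$ if $u\not\sim w$.

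There are at most $\Pi$ pads, each adjacent to at most $U$ others. By (\ref{sparse}) there are $O(n_0)$ vertices, where $n_0=\Pi V$. Each has $O(UV)$ neighbours, of which $O(V)$ have a given pad and $O(U)$ have a given label. In particular, the row and column sums of $(p_{uw})$ are $O(d)$.

\begin{lemma}\label{matrix}
In a good cell,
$$\Av\ \sup_{|f|,|g|\le1}\Bigl|\sum_{u\sim w}f(u)g(w)(A_{uw}-p_{uw})\Bigr|\ll n_0d^{3/4}L^{1/2}.$$
\end{lemma}

\begin{proof}
\emph{Step 1: independence.} Let $\Omega$ be the product of all primes in $\mathcal V\cup\bigcup\mathcal P_i$, so that $\Omega_{uw}\mid\Omega$ for $u\sim w$. We realize $\E$ as an expectation by writing
$$\xi=\xi^*+\sum_{v\in\mathcal V}\frac\Omega v\,\omega_v,$$
where $\xi^*\in(\R/\Omega\Z)^3$ and the $\omega_v\in(\Z/v\Z)^3$ are independent and uniform. Let $\E_v$ denote the average over $\omega_v$ alone. A function whose period divides $\Omega/v$ does not depend on $\omega_v$. The operator $\E_v$ preserves tameness and removes the factor $v$ from the period.

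The vectors $\mathbf c_{uw}$ are primitive. So for $v\in\{v_u,v_w\}$, varying $\omega_v$ moves $z_{uw}$ uniformly over a coset of $v^{-1}\Z$ modulo $1$. Since $p_{uw}<1/S<1/v$, we get
\begin{equation}\label{marg}
\E_{v_u}A_{uw}\le1/V,\qquad\E_{v_w}A_{uw}\le1/V,\qquad\E_{v_u}\E_{v_w}A_{uw}=p_{uw}+O(V^{-2}).
\end{equation}
Let $w\ne w'$ be neighbours of $u$. Over $\mathbb Q$ or $\Z/v\Z$, the forms $\ell_u\ell_w$ and $\ell_u\ell_{w'}$ are proportional only if $\ell_w$ and $\ell_{w'}$ are. This gives two facts, which also hold with rows and columns exchanged.
\begin{itemize}
\item[(a)] The variables $z_{uw}$ and $z_{uw'}$ are independent modulo $1$.
\item[(b)] They remain independent when only $\omega_{v_u}$ is random, unless $v_u\mid\det(\ell_w,\ell_{w'})$. This determinant is nonzero and has $O(L)$ prime factors.
\end{itemize}

\emph{Step 2: pruning.} For $u\sim w$, let $A^*_{uw}\ge A_{uw}$ be the indicator that $I+z_{uw}$ meets $a'^{-1}\Z$, where $D_w=D_0a'$. It has period $\Omega_{uw}/a'=D_uv_uv_w$ and mean $O(1/V)$. Let $C_1$ be a large constant. Define $\widetilde A_{uw}=0$ if
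\begin{itemize}
\item[(i)] $\sum_{w':D_{w'}=D_w}\E_{v_{w'}}A_{uw'}>C_1/Y$, or
\item[(ii)] $A^*_{uw'}=1$ for some neighbour $w'\ne w$ of $u$ with $v_{w'}=v_w$,
\end{itemize}
or if one of the conditions (i$'$), (ii$'$) obtained by exchanging the roles of rows and columns holds. Otherwise let $\widetilde A_{uw}=A_{uw}$. All four conditions have period dividing $\Omega_{uw}$. So $\widetilde A_{uw}$ is tame, and it depends only on $\xi^*,\omega_{v_u},\omega_{v_w}$.

The sum in (i) depends only on $\xi^*$ and $\omega_{v_u}$. It has mean $O(1/Y)$ and, by (a) and (\ref{marg}), variance $O(1/(YV))$. Hence (i) has probability $O(Y/V)$. By (\ref{marg}), the probability that (i) holds and $A_{uw}=1$ is $O(Y/V^2)$. By (a), the probability that (ii) holds and $A_{uw}=1$ is $O(U/V^2)$. By symmetry,
\begin{equation}\label{lost}
\E(A_{uw}-\widetilde A_{uw})\ll U/V^2.
\end{equation}

Let $T=(\widetilde A_{uw}-p_{uw})$, and let $T_v$ consist of the rows of $T$ with label $v$. Put
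$$\Gamma=\sum_{v\in\mathcal V_1}\E_v(T_v^{\mathsf T}T_v),\qquad\Delta=T^{\mathsf T}T-\Gamma.$$

\emph{Step 3: we show that $\Av\|\Delta\|\ll d^{3/2}L$.} Fix a row $u$ and condition on $\xi^*$ and $\omega_{v_u}$. By (ii), the columns with a given label contribute $0$ or $1$ to $\sum_w\widetilde A_{uw}$. These contributions are independent, and by (i) their total mean is at most $UC_1/Y=C_1d$. By Chernoff's inequality the row sum exceeds $6C_1d$ with probability at most $2^{-d}$.

Take a union bound over $u$ and the $O(V^3)$ values of $\omega_{v_u}$, and recall that $d\ge L^{49}$. With probability $1-O(e^{-L^2})$, the variables $\xi^*$ and $(\omega_v)_{v\in\mathcal V_2}$ are such that all absolute row sums of $T$ are $O(d)$ for \emph{every} choice of $(\omega_v)_{v\in\mathcal V_1}$. Condition on such values.

The matrices $T_v$ are now independent. By (ii$'$), each has absolute column sums $O(1)$, so $\|T_v^{\mathsf T}T_v\|\ll d$ by Schur's test. By (i$'$) we have $\sum_u\E_{v_u}|T_{uw}|\ll d$ for every $w$. So the absolute row sums of $\Gamma$ are $O(d^2)$, and $\|\Gamma\|\ll d^2$. Thus $\Delta$ is a sum of independent centered matrices of norm $O(d)$, and the sum of their expected squares has norm $O(d\|\Gamma\|)=O(d^3)$. By Theorem \ref{bern}, $\|\Delta\|\le d^{3/2}L$ outside an event of probability $O(e^{-c_1L^2})$, for some $c_1>0$.

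Always $\|\Delta\|\ll n_0^2\le W^2$. With $k=\lceil\log W\rceil$, it follows that
$$\E\operatorname{tr}\Delta^{2k}\ll W(d^{3/2}L)^{2k}.$$
Each entry of $\Delta$ is a sum of $O(W)$ tame functions. So the trace is a sum of $W^{O(k)}=Z^{o(1)}$ products of $2k$ tame functions. By (\ref{transfer}), the same bound holds for $\Av\operatorname{tr}\Delta^{2k}$. H\"older's inequality gives the claim.

\emph{Step 4: we show that $\Av\sum_{w,w'}|\Gamma_{ww'}|\ll n_0d$.} Write $\Gamma_{ww'}=\sum_D\Gamma_{wDw'}$, where
$$\Gamma_{wDw'}=\sum_{u:D_u=D}\E_{v_u}(T_{uw}T_{uw'}).$$
The summands have the common period $[D,D_w,D_{w'},v_w,v_{w'}]$, so $|\Gamma_{wDw'}|$ is tame. By (\ref{transfer}) it suffices to bound $\sum\E|\Gamma_{wDw'}|$.

We first undo the pruning. Put $T^\circ_{uw}=A_{uw}-p_{uw}$ and $r_u=\sum_wA_{uw}$. By (a), $r_u$ has mean and variance $O(d)$. By (\ref{lost}), the event $\mathcal B_u$ that row $u$ is altered has probability $O(U^2/V)$. Replacing $T$ by $T^\circ$ therefore costs
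$$\ll\sum_u\E\bigl((r_u+d)^2\one_{\mathcal B_u}\bigr)\ll n_0(d+d^2U^2/V)\ll n_0d.$$
After this replacement, the terms with $w=w'$ contribute at most $\sum p_{uw}\ll n_0d$.

There are $O(n_0U^2V)$ relevant triples $(w,D,w')$ with $w\ne w'$. Put $t_{uw}=\E_{v_u}T^\circ_{uw}$. This is a function of $z_{uw}$, bounded by $1/V$. By (b), for a given triple we have $\E_{v_u}(T^\circ_{uw}T^\circ_{uw'})=t_{uw}t_{uw'}$ for all but $O(L)$ rows $u$ with pad $D$. For the exceptional rows both sides have mean absolute value $O(V^{-2})$, by (a). So, with a total error $O(n_0U^2L/V)$, we may replace $\Gamma_{wDw'}$ by
$$\Gamma'_{wDw'}=\sum_{u:D_u=D}t_{uw}t_{uw'}\ll1/V.$$
The $O(n_0U^2)$ triples with $v_w=v_{w'}$ contribute $O(n_0)$.

Suppose that $v_w\ne v_{w'}$. Square $\Gamma'_{wDw'}$ and average first over $\omega_{v_w}$, on which the factors $t_{uw'}$ do not depend. By (b) and (\ref{marg}), we have $\E_{v_w}(t_{uw}t_{u'w})\ll V^{-4}$ unless $v_w\mid\det(\ell_u,\ell_{u'})$. Let $j(w,D)$ count the pairs $u,u'$ with pad $D$, equal or not, for which this divisibility holds. Then
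$$\E|\Gamma'_{wDw'}|^2\ll V^{-4}(1+j(w,D)).$$
The sum of $j(w,D)$ over the $O(V)$ columns $w$ with a given pad is $O(V^2L)$. So the sum of $(1+j(w,D))^{1/2}$ over these columns is $O(V^{3/2}L^{1/2})$. There are at most $\Pi U^2$ choices of the three pads, and then $O(V)$ choices of $w'$. The total is
$$\ll\Pi U^2V\cdot V^{3/2}L^{1/2}\cdot V^{-2}=n_0U^2L^{1/2}V^{-1/2}\le n_0,$$
since $V\ge Y^{10}$. This completes Step 4.

\emph{Step 5: conclusion.} For every $\xi$ and all $|f|,|g|\le1$, Cauchy's inequality bounds the sum in the lemma by
$$\sum_{u\sim w}(A_{uw}-\widetilde A_{uw})+O\Bigl(n_0^{1/2}\Bigl(n_0\|\Delta\|+\sum_{w,w'}|\Gamma_{ww'}|\Bigr)^{1/2}\Bigr).$$
Apply $\Av$. The first term gives $O(n_0)$, by (\ref{transfer}) and (\ref{lost}). Steps 3 and 4 bound the second by $O(n_0d^{3/4}L^{1/2})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{meansq} for Type II]
Up to $O(XL^9)$, the sum $\Sigma$ is $1/\#\mathcal D$ times the sum of the terms in the cells $i+\kappa B$, with $0\le i<B$ and $0\le\kappa<R$. By (\ref{sparse}), a cell has $O(1)$ terms for each triple $(D_0,s,s')$. The values of $i$ that are not good therefore contribute $O(S^2BR/W)=O(XS/D^*)$.

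Next consider the triples for which $D_0ss'$ is not squarefree. Since all $P_i$ and $V$ are at least $L^K$, there are $O(S^2L^{1-K})$ of them for each $D_0$. For a term in a good cell, (\ref{transfer}) gives $\Av|A_{uw}-p_{uw}|\ll1/S$. These triples thus contribute $O(XSL^{1-K})$.

The remaining terms have $v\ne v'$. Their sum is four times the average, over all partitions of $\mathcal V$, of the sum restricted to $v\in\mathcal V_1$ and $v'\in\mathcal V_2$. Lemma \ref{matrix} applies to each restricted sum, because the supremum there allows the coefficients to depend on $\kappa$. By (\ref{pads}), these terms contribute
$$\ll\frac{BR}{\#\mathcal D}\,\Pi Vd^{3/4}L^{1/2}\ll XSL^{3/2}d^{-1/4}\ll XSL^{2-K/40}.$$
This proves the proposition, and with it Theorems \ref{main} and \ref{typical}.
\end{proof}

\end{document}
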